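# On maximal eigenfunction growth for convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the size of the Dirichlet and Neumann eigenfunctions of a billiard table. In dimension $n$, a normalized eigenfunction of frequency $\lambda$ is $O(\lambda^{(n-1)/2})$, and the radial modes of a ball attain this rate. We prove that no other bounded convex domain of $\mathbb R^n$ with real-analytic boundary attains it. For this class of tables, and in every dimension, this solves the problem of maximal eigenfunction growth raised by Sogge and Zelditch and by Grieser.

The geometric part of the proof develops the variational treatment of focal points introduced by Baranzini, Barutello, De Blasi and Terracini for Kepler billiards. Loops at a focal point maximize length, and this forces their successive chords to approach diameters.

The analytic part holds on every compact Riemannian manifold with smooth boundary: maximal growth at a point, interior or not, requires a positive measure of recurrent directions. In particular, we prove a conjecture of Jung and Zelditch on Cauchy data, previously established for concave boundaries.

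**Contents.** 1. Introduction. 2. Preliminaries and local estimates. 3. Existence of recurrent directions. 4. A rigidity result for the ball. 5. Final remarks and comments. A. Proofs of Section 2. B. Proof of Proposition 4.6.

## 1. Introduction

Let $(M,g)$ be a compact Riemannian manifold of dimension $n\ge2$ with smooth boundary, for instance the closure of a bounded domain $\Omega\subset\mathbb R^n$. As a *billiard table*, $M$ carries the geodesic motion with elastic reflection at $\partial M$. As a *drum*, it carries the modes of vibration
$$-\Delta u=\lambda^2u,\qquad \|u\|_{L^2(M)}=1,$$
with the Dirichlet or the Neumann boundary condition. One of the two conditions is fixed throughout the paper. For $\lambda\ge1$ these modes satisfy
$$\|u\|_{L^\infty(M)}\le C\lambda^{\frac{n-1}2}.\tag{1.1}$$
This is the bound of Levitan, Avakumović and Hörmander; for manifolds with boundary see Grieser [5] and Sogge [12]. One says that $M$ has *maximal eigenfunction growth* if the right-hand side cannot be replaced by $o(\lambda^{(n-1)/2})$. Round spheres and Euclidean balls are the basic examples. The following problem was posed in [14] for closed manifolds and in [5] for manifolds with boundary.

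**Problem (Sogge–Zelditch, Grieser).** *Determine the manifolds with maximal eigenfunction growth.*

The known obstructions are dynamical. A unit vector $\omega$ at a point $c$ is a *loop direction* if the trajectory it generates comes back to $c$. It is *recurrent* if the trajectory comes back with directions arbitrarily close to $\omega$ (see Definition 2.1).

**Theorem (Sogge–Toth–Zelditch, [13]).** *If a closed manifold has maximal eigenfunction growth, then at some point the recurrent directions have positive measure.*

This refines results of Safarov [10] and of Sogge and Zelditch [14], and was further developed by Galkowski [4] and by Canzani and Galkowski [2]. On a closed analytic surface, maximal growth forces a point through which all geodesics are closed [15]. None of these conditions identifies the metric, and it is asked in [15] whether such a surface must be one of revolution.

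Less is known near a boundary, because of the rays that graze it. A recent local proof of (1.1) is due to Christianson and Toth [3]. An improvement for the boundary values of eigenfunctions of Euclidean domains was announced as work in progress in [17]. Sogge and Zelditch [16] later proved such an improvement for concave boundaries, using the Melrose–Taylor parametrix, and the general case was left as a conjecture.

**Conjecture (Jung–Zelditch, [7]; see also [16]).** *Suppose that at every point of $\partial M$ the loop directions have measure zero. Then the eigenfunctions satisfy*
$$\sup_{\partial M}\big(|u|+\lambda^{-1}|\partial_\nu u|\big)=o\big(\lambda^{\frac{n-1}2}\big).$$

For Euclidean tables, the Problem takes the form of a rigidity question.

**Question.** *Does any convex analytic table other than the ball have maximal eigenfunction growth?*

Loops alone cannot decide this. All directions at a focus of an ellipse are loop directions, and [1, Section 4.1] constructs an infinite-dimensional family of convex analytic tables having a point with the same property. We show that the answer is nevertheless negative, even for superpositions of modes with nearby frequencies.

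**Definition 1.1.** A *cluster sequence* consists of numbers $\lambda_k\to\infty$ and functions $u_k$ with $\|u_k\|_{L^2}=1$, where $u_k$ is a linear combination of eigenfunctions with frequencies in $[\lambda_k-\delta_k,\lambda_k+\delta_k]$ and $\delta_k\to0$. It *peaks* at $c\in M$ if there are points $x_k\to c$ such that
$$\limsup_{k\to\infty}\ \lambda_k^{-\frac{n-1}2}\big(|u_k(x_k)|+\lambda_k^{-1}|\nabla u_k(x_k)|\big)>0 .$$

**Theorem 1.2.** *Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded convex domain with real-analytic boundary. Then $\Omega$ has maximal eigenfunction growth if and only if it is a ball. More precisely, if $\Omega$ is not a ball, every cluster sequence satisfies*
$$\|u_k\|_{L^\infty(\Omega)}=o\big(\lambda_k^{\frac{n-1}2}\big).$$
*In a ball, the same estimate holds outside any neighborhood of the center.*

The curvature of $\partial\Omega$ is allowed to vanish. In the statement about cluster sequences, neither convexity nor analyticity can be dropped (Section 4.1).

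The link between eigenfunctions and trajectories is provided by the next result, which makes no assumption on the shape of the boundary.

**Theorem 1.3.** *Let $(M,g)$ be a compact Riemannian manifold with smooth boundary. If a cluster sequence peaks at a point $c$, in the interior or on the boundary, then the recurrent directions at $c$ have positive measure.*

Recurrent directions are loop directions, and $\partial M$ is compact. Hence we obtain the following.

**Corollary 1.4.** *The Jung–Zelditch conjecture is true. It remains true if only the recurrent directions at boundary points are assumed to have measure zero.*

### Outline of the proofs

The geometric idea comes from the work of Baranzini, Barutello, De Blasi and Terracini on planar Kepler billiards [1]. They study the perimeter of triangles having one vertex at $c$ and two on the boundary. On an analytic table, either the critical triangles are isolated, or every ray from $c$ closes up after two bounces. In the second case $c$ is called *focal*, and all these triangles are global maxima of the perimeter [1, Lemma 3.5 and Proposition 3.7]. Ellipses are then recognized from the way rays through focal points approach a two-periodic orbit.

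In Section 4 we apply this maximality to loops with $N$ bounces, in any dimension, and let $N\to\infty$. A loop that is longest among all its competitors must keep up with the path running back and forth along a diameter. Hence the chords of every trajectory issuing from a focal point approach diameters, and only diameters can be recurrent. If a positive measure of chords through $c$ are diameters, the table is a ball.

Sections 2 and 3 prove Theorem 1.3 without any parametrix near grazing rays. Following Smith and Sogge [11], we reflect across the boundary and obtain an equation with Lipschitz coefficients. This regularity suffices to split a wave into narrow beams and to control each beam by its flux. As in [2, 4, 13], the directions are divided into a set of small measure and finitely many sets that never return to themselves. The grazing directions go into the first set, whose contribution is bounded through its measure alone. For the other sets, the flux estimate moves the problem into the interior, where propagation of singularities applies.

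## 2. Preliminaries and local estimates

We identify vectors and covectors, and set $P=\sqrt{-\Delta}$. Let $X$ be the unit tangent bundle of $M$, with each vector at a boundary point identified with its mirror image. A *ray* is a generalized bicharacteristic $z:\mathbb R\to X$ in the sense of Melrose and Sjöstrand. We use only the following facts, from [9] and [6, Chapter XXIV].

**(R1)** Rays are continuous. Over the interior they are unit speed geodesics, and near a transversal impact they are geodesics reflected once. The family of rays is invariant under time translations and compact for locally uniform convergence.

**(R2)** Let $f\in L^2(M)$ have compact support in the interior. Every unit vector over the interior that belongs to $\mathrm{WF}(\cos(tP)f)$ equals $z(t)$ or $z(-t)$ for some ray $z$ with $z(0)\in \mathrm{WF}(f)$.

**(R3)** If no geodesic has contact of infinite order with $\partial M$, a ray is determined by any one of its points. In a convex Euclidean domain, the geodesics of the boundary are rays.

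Let $S_c$ be the fiber of $X$ over $c$, with its surface measure. It is a sphere if $c$ is interior and a closed hemisphere if $c\in\partial M$.

**Definition 2.1.** For $\omega,\omega'\in S_c$, write $\omega\rightsquigarrow\omega'$ if some ray satisfies $z(0)=\omega$ and $z(t)=\omega'$ with $t>0$. We call $\omega$ a *loop direction* if such an $\omega'$ exists, and *recurrent* if $\inf\{|\omega-\omega'|:\omega\rightsquigarrow\omega'\}=0$.

Fix $c\in M$ and coordinates $x=(x',x_n)$ centered at $c$ in which $G=(g^{ij})$ satisfies $G(0)=I$.

* If $c\in\partial M$, we use boundary normal coordinates, so that $M=\{x_n\ge0\}$ and $g^{in}=\delta^{in}$. We write $\bar x=(x',-x_n)$ and extend $G$ evenly. For $u$ in the domain of $\Delta$, we denote by $\tilde u$ its odd extension in the Dirichlet case and its even extension in the Neumann case.
* If $c$ is interior, we put $\bar x=x$ and $\tilde u=u$.

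In both cases $G$ is Lipschitz near $0$, say with constant $\Lambda$. Let $B_r=B(0,r)$ denote Euclidean balls, let $S$ be the unit sphere of $\mathbb R^n$, and put $D=-i\partial$. Norms without a subscript are $L^2$ norms or $L^2$ operator norms.

For small $r$, let $G_r=(g_r^{ij})$ equal $G(x)$ on $B_r$ and $G(rx/|x|)$ outside $B_r$. Then $G_r$ is $\Lambda$-Lipschitz and $|G_r-I|\le\Lambda r$ on $\mathbb R^n$. Fix a radial function $\chi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$. For $0<h\le1$ set
$$L_r=\sum_{i,j}g_r^{ij}\,hD_i\,hD_j-1,\qquad v_r=\chi(x/r)\,\tilde u,\qquad \|v\|_{2,h}=\|(1+|hD|^2)v\|.$$
For $\nu\in S$ we also use the norm
$$[w]_\nu=\sup_{s\in\mathbb R}\ \|w\|_{L^2(\{x\cdot\nu=s\})}.$$
Constants denoted by $C$ depend only on $M$, the chart and cutoffs fixed once and for all. Any other dependence is indicated.

The next four lemmas are proved in Appendix A.

**Lemma 2.2.** *Let $a\in C_c^\infty(\mathbb R^n)$ and $v\in H^2(\mathbb R^n)$.*

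*(i) We have $\|L_r\,a(hD)v\|\le\sup|a|\,\|L_rv\|+C_ah\|v\|_{2,h}$.*

*(ii) If $a=1$ near $S$ and $r$ is small, depending on $a$, then*
$$\|(1-a(hD))v\|_{2,h}\le C_a\big(\|L_rv\|+h\|v\|_{2,h}\big).$$

The second lemma is a form, for Lipschitz coefficients, of the energy estimate obtained by treating one space variable as time (compare [8]).

**Lemma 2.3.** *There is $\sigma=\sigma(n)\in(0,\frac12)$ with the following property. Let $\theta,\nu\in S$ satisfy $|\theta\cdot\nu|\ge\gamma>0$, and let $\Lambda r\le\sigma\gamma$. Let $w=a(hD)v$, where $v\in L^2(\mathbb R^n)$ and $a$ is smooth and supported in $\{|\xi-\theta|\le\sigma\gamma\}$. Then*
$$[w]_\nu^2\le\frac C\gamma\,\|w\|\big(\|w\|+h^{-1}\|L_rw\|\big).$$

We fix once and for all functions $b_1,\dots,b_m\in C_c^\infty(\mathbb R^n;[0,1])$ and points $\theta_i'\in S$ such that $\operatorname{supp}b_i\subset B(\theta'_i,\sigma)$ and $\sum b_i=1$ near $S$.

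**Lemma 2.4.** *There is $r_0>0$ such that the following holds. Let $u$ belong to the domain of $\Delta$, and put $E_h(u)=\|u\|+h^{-1}\|(h^2\Delta+1)u\|$. Then, for $0<h\le r\le r_0$,*
$$\|\tilde u\|_{L^2(B_r)}\le Cr^{1/2}E_h(u),\qquad \|v_r\|_{2,h}\le CE_h(u),\qquad \|L_rv_r\|\le Chr^{-1/2}E_h(u).$$

When dealing with a cluster sequence we write $u=u_k$, $\lambda=\lambda_k$ and $h=1/\lambda$. Then $E_h(u)\le2$ for large $k$.

**Lemma 2.5.** *For a cluster sequence, for large $k$ and for all $x\in M$ near $c$,*
$$h^{\frac{n-1}2}\big(|u(x)|+h|\nabla u(x)|\big)\le C\big(h^{-1/2}\|\tilde u\|_{L^2(B(x,h))}+h^{1/2}\big).$$

For exact eigenfunctions, estimates of the type of Lemma 2.5 and of the first bound in Lemma 2.4 appear in [3].

## 3. Existence of recurrent directions

In this section we prove Theorem 1.3. We fix a cluster sequence and a point $c$ at which the recurrent directions have measure zero, and show that the sequence does not peak at $c$.

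### 3.1. Averaging along the wave group

For a compact set $V\subset X$ and $T\ge1$, consider the set of return times
$$\Theta_T(V)=\{t\in[-T,T]:\ z(0),z(t)\in V\text{ for some ray }z\}.$$
By (R1) it is closed and symmetric about $0$.

**Lemma 3.1.** *Let $\phi$ be a smooth function with values in $[0,1]$, compactly supported in the chart and in the interior of $M$. Let $a\in C_c^\infty(\mathbb R^n\setminus\{0\};[0,1])$ and*
$$V=\{(x,\xi/|\xi|_g):x\in\operatorname{supp}\phi,\ \xi\in\operatorname{supp}a\}.$$
*Then, for fixed $r\le r_0$ and $T\geq 1$,*
$$\limsup_{k\to\infty}\|\phi\,a(hD)v_r\|^2\le C\,\frac{|\Theta_T(V)|}{T}.$$

*Proof.* Take a cutoff $\phi_1$ of the same kind as $\phi$, equal to $1$ near $\operatorname{supp}\phi$. Regard $A=\phi\,a(hD)\,\phi_1\chi(\cdot/r)$ as an operator on $L^2(M)$. Then $\|A\|\le C$ and $\phi\,a(hD)v_r=Au+O_{L^2}(h^\infty)$.

Let $\rho\ge0$ be an even Schwartz function with $\rho(0)=2$ and $\operatorname{supp}\hat\rho\subset[-1,1]$. Let $\Pi$ be the spectral projector of $P$ on $[\lambda-\delta_k,\lambda+\delta_k]$. Since $T\delta_k\to0$, for large $k$ we have
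$$\Pi\le\rho(T(P-\lambda))+\rho(T(P+\lambda))=\frac1{\pi T}\int\hat\rho(t/T)\cos(t\lambda)\cos(tP)\,dt .$$
Therefore
$$\|Au\|^2\le\|A\Pi A^*\|\le\frac CT\int_{-T}^T\|A\cos(tP)A^*\|\,dt .$$
The integrand is bounded by $C$. By dominated convergence, it suffices to show that it tends to zero for each $t\notin\Theta_T(V)$.

For such a $t$, (R1) gives a neighborhood $V'$ of $V$ such that no ray joins $V'$ to $V'$ in time $\pm t$. Choose a classical pseudodifferential operator $Q$ of order zero, independent of $h$, whose kernel is compactly supported in the interior. We require that $Q$ be microsupported in the cone over $V'$ and microlocally equal to the identity near the cone over $V$. Then $\|A(I-Q)\|\to0$.

By (R2), the operator $Q\cos(tP)Q^*$ maps $L^2$ into $C^\infty$. By the closed graph theorem it is bounded from $L^2$ to $H^1$, hence compact on $L^2$. Since $a$ vanishes near $0$, we have $A\to0$ strongly. Thus $\|AQ\cos(tP)Q^*A^*\|\to0$, as required. ∎

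### 3.2. Sets of directions without returns

**Lemma 3.2.** *For every $\varepsilon>0$ there are $\gamma\in(0,1]$, compact sets $K_1,\dots,K_N\subset S$ and points $\theta_l\in K_l$ with the following properties.*

*(i) The complement of $\bigcup K_l$ in $S$ has measure less than $\varepsilon$.*

*(ii) Every $\omega\in K_l$ satisfies $|\omega_n|\ge\gamma$ and $|\omega-\theta_l|\le\sigma\gamma/2$.*

*(iii) For every $T\ge1$ there is $\eta\in(0,\sigma\gamma/2]$ such that $\Theta_T(V)\subset[-12r,12r]$ whenever $r\le\eta$ and, for some $l$, the compact set $V$ consists of vectors $(x,\xi/|\xi|_g)$ with $|x|\le3r$ and with $\xi$ or $\bar\xi$ within distance $\eta$ of $K_l$.*

*Proof.* Let $q:S\to S_c$ be the identity if $c$ is interior, and $q(\omega)=(\omega',|\omega_n|)$ otherwise. Put
$$R_\delta=\{\omega\in S_c:\ \omega\rightsquigarrow\omega_1\text{ for some }\omega_1\text{ with }|\omega-\omega_1|\le\delta\}.$$
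By (R1), each $R_\delta$ is a countable union of compact sets. As $\delta\downarrow0$ these sets decrease to the set of recurrent directions, so $|R_\delta|\to0$.

Hence, for some $\delta>0$, there is a compact set $K\subset S$ with $|S\setminus K|<\varepsilon$ that avoids both $q^{-1}(R_\delta)$ and the equator $\{\omega_n=0\}$. Let $\gamma=\min_K|\omega_n|$. Cover $K$ by finitely many closed balls of radius $\frac12\min(\delta,\sigma\gamma)$ with centers $\theta_l\in K$, and let $K_l$ be their intersections with $K$. This gives (i) and (ii). Moreover $q(K_l)$ avoids $R_\delta$ and has diameter at most $\delta$, so
$$\text{no }\omega,\omega_1\in q(K_l)\text{ satisfy }\omega\rightsquigarrow\omega_1.\tag{3.1}$$

To prove (iii), consider first short times. Geodesics have bounded acceleration in the chart. So there is $t_0>0$, depending on $\gamma$, with the following property when $\eta$ is small. For $|t|\le t_0$, a ray starting in $V$ stays in the chart and satisfies $|\dot x_n|\ge\gamma/4$; in particular it has at most one impact, which is transversal. Unfolding this reflection gives a $C^1$ curve $y$ with $|y(t)|=|x(t)|$, $|\dot y(0)|\ge\frac34$ and $|\dot y(t)-\dot y(0)|\le\frac14$. Thus $|y(t)-y(0)|\ge|t|/2$, and a return to $V$ with $|t|\le t_0$ requires $|t|\le12r$.

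If (iii) failed along a sequence $\eta\to0$, we would therefore have returns at times in $[t_0,T]$, for a fixed $l$ after passing to a subsequence. By (R1), a limit of the corresponding rays would contradict (3.1). ∎

### 3.3. The pointwise bound

*Proof of Theorem 1.3.* Let $x_k\to c$. By Lemma 2.5, it is enough to prove that
$$h^{-1/2}\|\tilde u\|_{L^2(B(x_k,h))}\to0 .\tag{3.2}$$
Fix $\varepsilon>0$ and take $\gamma,K_1,\dots,K_N$ from Lemma 3.2. Then fix $T\ge1$ and the corresponding $\eta$.

*Step 1: the decomposition.* Choose $a_l\in C_c^\infty(\mathbb R^n;[0,1])$, supported within distance $\eta$ of $K_l$, such that $a=\sum a_l$ is at most $1$ and equals $1$ near $\bigcup K_l$. The compact set $Z=S\cap\operatorname{supp}(1-a)$ has measure less than $\varepsilon$. The same is then true of its orthogonal projection on any hyperplane.

As $\tau\downarrow0$, the compact sets $\operatorname{supp}(1-a)\cap\{||\xi|-1|\le\tau\}$ decrease to $Z$, and their projections decrease to that of $Z$. We can therefore choose $\psi\in C_c^\infty(\mathbb R^n;[0,1])$, equal to $1$ near $S$, such that the symbols $a_i'=b_i(1-a)\psi$ satisfy
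$$\big|\text{projection of }\operatorname{supp}a_i'\text{ on }(\theta_i')^\perp\big|<\varepsilon,\qquad i=1,\dots,m.\tag{3.3}$$
The sum $a_*=\sum a_l+\sum a_i'$ equals $1$ near $S$.

Now fix $r\le\min(r_0,\eta,1/T)$ so small that:

* $\Lambda r\le\sigma\gamma$;
* Lemma 2.2(ii) applies to $a_*$;
* the constants $C_{a_l}$ and $C_{a_i'}$ of Lemma 2.2(i) are at most $r^{-1/2}$.

Write
$$v_r=\sum_{l=1}^Nw_l+\sum_{i=1}^mw_i'+w_*,\qquad w_l=a_l(hD)v_r,\quad w_i'=a_i'(hD)v_r .$$
By Lemmas 2.2 and 2.4, $\|w_*\|=O(h)$ as $k\to\infty$. By the same lemmas, for large $k$ each $w\in\{w_l,w_i'\}$ satisfies
$$\|w\|\le Cr^{1/2},\qquad \|w\|+h^{-1}\|L_rw\|\le Cr^{-1/2},\tag{3.4}$$
with $C$ independent of $\varepsilon$, $T$ and $r$.

*Step 2: the set of small measure.* Apply Lemma 2.3 with $\theta=\nu=\theta_i'$ and with $1$ in place of $\gamma$. Together with (3.4), it gives $[w_i']_{\theta_i'}\le C$.

By (3.3), the restriction of $w_i'$ to a hyperplane orthogonal to $\theta'_i$ has Fourier transform supported in a set of measure at most $\varepsilon h^{1-n}$. Fourier inversion and the Cauchy–Schwarz inequality yield $\sup|w_i'|^2\le C\varepsilon h^{1-n}$. Hence
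$$\|w_i'\|^2_{L^2(B(x_k,h))}\le C\varepsilon h.\tag{3.5}$$

*Step 3: the sets without returns.* Let $\nu=(0,\dots,0,1)$. Lemma 2.3 with $\theta=\theta_l$, together with (3.4), gives
$$[w_l]_\nu^2\le C\gamma^{-1}r^{-1/2}\|w_l\|\le C\gamma^{-1}.\tag{3.6}$$
We improve the bound on $\|w_l\|$ by splitting $\mathbb R^n$ into regions.

Outside $B_{2r}$, the norm of $w_l$ is $O(h^\infty)$, because $v_r$ is supported in $B_r$. By (3.6), the slab $\{|x_n|\le r^2\}$ contributes at most $Cr^2/\gamma$ to $\|w_l\|^2$.

For the region $B_{2r}\cap\{x_n\ge r^2\}$, choose $\phi$ equal to $1$ there and supported in $B_{3r}\cap\{x_n>0\}$. Lemmas 3.1 and 3.2(iii) give $\limsup\|\phi w_l\|^2\le Cr/T$.

The region $B_{2r}\cap\{x_n\le-r^2\}$ is treated in the same way if $c$ is interior. If $c\in\partial M$, the parity of $v_r$ gives $w_l(\bar x)=\pm(\bar a_l(hD)v_r)(x)$, where $\bar a_l(\xi)=a_l(\bar\xi)$. We then apply the same two lemmas to $\bar a_l$.

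Since $r\le1/T$, it follows that $\limsup\|w_l\|^2\le Cr/(\gamma T)$. We insert this in the first inequality of (3.6). As a ball of radius $h$ lies in a slab of width $2h$, we obtain
$$\limsup_{k\to\infty}\ h^{-1}\|w_l\|^2_{L^2(B(x_k,h))}\le2\limsup_{k\to\infty}\ [w_l]^2_\nu\le C\gamma^{-3/2}T^{-1/2}.\tag{3.7}$$

*Step 4: conclusion.* For large $k$ we have $\tilde u=v_r$ on $B(x_k,h)$. By (3.5), (3.7) and the bound on $w_*$,
$$\limsup_{k\to\infty}\ h^{-1/2}\|\tilde u\|_{L^2(B(x_k,h))}\le C\varepsilon^{1/2}+CN\gamma^{-3/4}T^{-1/4}.$$
The numbers $N$ and $\gamma$ do not depend on $T$. Letting $T\to\infty$ and then $\varepsilon\to0$ proves (3.2). ∎

## 4. A rigidity result for the ball

Let $\Omega\subset\mathbb R^n$ now be bounded and convex, with real-analytic boundary and diameter $d$. We prove the following statement about its billiard.

**Theorem 4.1.** *Let $c\in\overline\Omega$.*

*(i) If the loop directions at $c$ have positive measure, then $c$ is interior, and every trajectory leaving $c$ is back at $c$ after two bounces, at time $2d$.*

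*(ii) If the recurrent directions at $c$ have positive measure, then $\Omega$ is a ball centered at $c$.*

In the plane, (i) says that the self-focal points of [16], defined by a positive measure of loops with any number of bounces, are exactly the focal points of [1].

We first check that rays are ordinary billiard trajectories. A line having contact of infinite order with $\partial\Omega$ would, by analyticity, be contained in this bounded set. So (R3) applies, and $\partial\Omega$ contains no segment. Every chord is therefore transversal to $\partial\Omega$ at both ends.

Let $\omega\in S_c$, not tangent to the boundary if $c\in\partial\Omega$. It generates an infinite sequence of impact points $x_1(\omega),x_2(\omega),\dots$, each analytic in $\omega$ by the implicit function theorem. This polygonal line has infinite length. Otherwise, by (R1), the ray following it would reach a vector tangent to $\partial\Omega$ in finite time. The geodesic of $\partial\Omega$ through that vector would be a second ray, against (R3). Thus the polygonal line is the whole forward ray.

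**Definition 4.2.** A point $c\in\Omega$ is *focal of order $p\ge1$* if $c\in[x_p(\omega),x_{p+1}(\omega)]$ for every $\omega\in S$.

The next lemma is the analytic dichotomy used in [14] and [1]. Its boundary case was observed in [17].

**Lemma 4.3.** *If the loop directions at $c\in\overline\Omega$ have positive measure, then $c$ is interior and focal of some order.*

*Proof.* Let $c\in\Omega$. For some $p\geq1$, the analytic map $\omega\mapsto(x_p-c)\wedge(x_{p+1}-c)$ vanishes on a set of positive measure. It then vanishes on all of $S$, and $c$ is focal of order $p$.

Let $c\in\partial\Omega$. The same argument gives $p$ such that $x_p(\omega)=c$ on the whole open hemisphere of inward directions. Let $\omega$ tend to a tangent direction $\omega_0$. The line $c+\mathbb R\omega_0$ meets $\overline\Omega$ only at $c$, so $x_1(\omega)\to c$, and the reflected direction also tends to $\omega_0$. By induction, the directions of the first $p$ chords all tend to $\omega_0$. Hence $(x_p(\omega)-c)\cdot\omega_0>0$ for $\omega$ close to $\omega_0$, a contradiction. ∎

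**Lemma 4.4.** *Let $c\in\Omega$, $y\in\overline\Omega$ and $N\ge1$. Among the polygonal lines $c,y_1,\dots,y_N,y$ with $y_j\in\partial\Omega$, each longest one has distinct consecutive vertices and is a billiard trajectory.*

*Proof.* Put $y_0=c$ and $y_{N+1}=y$. If $y_j=y_{j+1}$ for some $1\le j\le N$, then moving $y_j$ off the segment $[y_{j-1},y_{j+1}]$ increases the length. So consecutive vertices are distinct, and the length is differentiable at the maximizer.

Criticality in $y_j$ says that the incoming and outgoing unit vectors have the same tangential component. By convexity the first points outward and the second inward. This is the reflection law. ∎

For $c\in\Omega$ put $x_0(\omega)=x_1(-\omega)$ and $\ell_j(\omega)=|x_{j+1}(\omega)-x_j(\omega)|$. In particular, $\ell_0(\omega)$ is the length of the chord through $c$ with direction $\omega$. The following proposition is the main step.

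**Proposition 4.5.** *Let $c$ be focal of order $p$. Then every loop at $c$ with $p$ bounces has length $pd$, and*
$$\sum_{j\ge0}\big(d-\ell_j(\omega)\big)\le d\qquad\text{for every }\omega\in S.\tag{4.1}$$

*Proof.* On $(\partial\Omega)^N$ consider the perimeter
$$\Psi_N(y_1,\dots,y_N)=|c-y_1|+\sum_{j=1}^{N-1}|y_j-y_{j+1}|+|y_N-c| .$$
For every $\omega$, the point $(x_1(\omega),\dots,x_p(\omega))$ is critical for $\Psi_p$. The function $\omega\mapsto\Psi_p(x_1(\omega),\dots,x_p(\omega))$ therefore has zero differential, and equals a constant $\ell$.

By iteration, every trajectory leaving $c$ is back at $c$ after $sp$ bounces, with length $s\ell$, for each integer $s\ge1$. By Lemma 4.4, a maximizer of $\Psi_{sp}$ is one of these loops. Hence $\max\Psi_{sp}=s\ell$.

Each side of a polygon in $\overline\Omega$ has length at most $d$. On the other hand, the vertices $y_j$ may be chosen to alternate between the ends of a diameter. Therefore
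$$(sp-1)d\le s\ell\le(sp+1)d .$$
Letting $s\to\infty$ gives $\ell=pd$.

Finally, the loop with $sp$ bounces is part of the chords numbered $0,\dots,sp$. So $\ell_0+\dots+\ell_{sp}\ge spd$ for every $s$, which is (4.1). ∎

*Proof of Theorem 4.1.* In both parts, Lemma 4.3 shows that $c$ is interior and focal of some order $p$.

We begin with (ii). Let $\omega$ be recurrent. There are indices $j_i\ge1$ such that the chord numbered $j_i$ passes through $c$, with direction $\omega_i\to\omega$. We may assume that $j_i\to\infty$. Indeed, if the indices are bounded, then some $\omega_i$ equals $\omega$, so the trajectory is periodic and we can use multiples of the period. The terms of (4.1) are nonnegative, hence
$$\ell_0(\omega)=\lim_i\ell_0(\omega_i)=\lim_i\ell_{j_i}(\omega)=d .$$

Thus the analytic function $\ell_0$ equals $d$ on a set of positive measure, and so everywhere. Every chord through $c$ is then a diameter, and is orthogonal to $\partial\Omega$ at its ends. It follows that $|x-c|$ has zero differential on the connected manifold $\partial\Omega$. So $\Omega$ is a ball centered at $c$.

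For (i) we use a recursion of Lax–Oleinik type. For $y\in\partial\Omega$, let $F_N(y)+Nd$ be the maximal length in Lemma 4.4, and put $F_0(y)=|c-y|$. Then
$$F_{N+1}(y)=\max_{x\in\partial\Omega}\big(F_N(x)+|x-y|\big)-d.\tag{4.2}$$
A maximizer for $F_p(y)$ is a billiard trajectory. It therefore consists of a loop of length $pd$ followed by the segment $[c,y]$. So $F_p=F_0$, and by (4.2) the sequence $(F_N)$ has period $p$.

Let $N=sp$. A maximizer for $F_N(y)$ has length at least $Nd$, so one of its $N$ chords has length at least $d-d/N$. Traversing that chord three times instead of once gives
$$F_2(y)=F_{N+2}(y)\ge F_N(y)-2d/N=F_0(y)-2d/N.$$
Letting $s\to\infty$, we get $F_2\ge F_0$. Since (4.2) is monotone, $F_0\le F_2\le\dots\le F_{2p}=F_0$. Thus $F_2=F_0$.

Now let $c,y_1,y_2,y$ be a maximizer for $F_2(y)$. Since $F_2=F_0$, the function $x\mapsto|c-x|-|y_2-x|$ attains its minimum on $\partial\Omega$ at $y$. So the unit vectors along $y-c$ and $y-y_2$ have the same tangential component at $y$. Both point outward, hence they coincide, and $c\in[y_2,y]$.

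It follows that $c,y_2,y_1,c$ is a billiard loop with initial direction $(c-y)/|c-y|$. As $y$ is arbitrary, $c$ is focal of order two. The length of the loops is $2d$ by Proposition 4.5. ∎

*Proof of Theorem 1.2.* Suppose that a cluster sequence is not uniformly $o(\lambda_k^{(n-1)/2})$ on a compact set $F\subset\overline\Omega$. Then a subsequence peaks at some $c\in F$. By Theorems 1.3 and 4.1(ii), $\Omega$ is a ball centered at $c$.

The converse is classical (see [5]). The radial function $w(x)=\int_Se^{i\lambda\omega\cdot x}\,d\omega$ is an eigenfunction of the unit ball when $\lambda$ is a positive zero of the Bessel function $J_{n/2-1}$ (Dirichlet) or $J_{n/2}$ (Neumann). It satisfies $w(0)=|S|$ and $|w(x)|\le C(\lambda|x|)^{-(n-1)/2}$. Hence $\|w\|_{L^2(B_1)}\le C\lambda^{-(n-1)/2}$, and the ball has maximal eigenfunction growth. ∎

### 4.1. Tables with spherical sectors

Analyticity spreads focusing from some directions to all of them, and convexity turns maximizers into trajectories. If either hypothesis is removed, two opposite spherical caps suffice to produce a peak. The following result is proved in Appendix B.

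**Proposition 4.6.** *Let $\Omega\subset B_1$ be a smooth domain containing the double cone $\{t\omega:0\le t<1,\ \omega\in U\}$, where $U=-U$ is a nonempty open subset of $S$. Then some cluster sequence satisfies $\|u_k\|_{L^\infty}\ge C^{-1}\lambda_k^{(n-1)/2}$.*

Let $U$ consist of two small caps. A slight inward deformation of the ball away from $\overline U$ gives a smooth, positively curved table which is not a ball. Removing from $B_1$ a small closed ball away from the cone gives an analytic, non-convex table. Proposition 4.6 applies to both.

## 5. Final remarks and comments

1. We have solved the Problem of the Introduction for convex analytic tables, and not for all manifolds. In particular, Proposition 4.6 concerns cluster sequences. We do not know whether exact eigenfunctions can attain (1.1) on a smooth convex table other than the ball.

2. Theorem 1.2 also improves $L^q$ bounds. In the plane, interpolation with the estimate $\|u\|_{L^8}\le C\lambda^{1/4}$ of [11] gives $\|u\|_{L^q}=o(\lambda^{1/2-2/q})$ for all $q>8$, on every convex analytic table other than the disc.

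3. The conjecture of [7] was motivated by the counting of nodal domains. As explained there, it allows the hypothesis on Cauchy data in [7, Theorem 1.3] to be replaced by the absence of self-focal boundary points. Corollary 1.4 makes this replacement available.

4. Our argument gives no rate in the $o(\cdot)$ estimates, since the time $T$ is kept fixed while $\lambda\to\infty$.

## Appendix A. Proofs of Section 2

*Proof of Lemma 2.2.* The commutator $[g_r^{ij},a(hD)]$ has kernel
$$\big(g_r^{ij}(x)-g_r^{ij}(y)\big)\,h^{-n}\,\check a\big((x-y)/h\big),$$
where $\check a$ is the inverse Fourier transform of $a$. By Schur's test, its norm is at most $\Lambda h\int|y||\check a(y)|\,dy$. Since $[L_r,a(hD)]=\sum[g_r^{ij},a(hD)]\,hD_i\,hD_j$, this proves (i).

For (ii), put $w=(1-a(hD))v$. On $\operatorname{supp}(1-a)$ we have $||\xi|^2-1|\ge\kappa_a(1+|\xi|^2)$ for some $\kappa_a>0$. Hence
$$\kappa_a\|w\|_{2,h}\le\|(|hD|^2-1)w\|\le\|L_rw\|+C\Lambda r\|w\|_{2,h}.$$
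For small $r$ the last term can be absorbed, and $\|L_rw\|$ is estimated by (i). ∎

*Proof of Lemma 2.3.* The function $w$ belongs to every Sobolev space, so $[w]_\nu<\infty$. Fix $\beta\in C_c^\infty(\mathbb R^n)$ equal to $1$ on the closed unit ball. On $w$, the operator $hD-\theta$ agrees with the Fourier multiplier
$$(hD-\theta)\,\beta\Big(\frac{hD-\theta}{\sigma\gamma}\Big).$$
By scaling, this is convolution with a kernel of $L^1$ norm at most $C_n\sigma\gamma$. The norm $[\,\cdot\,]_\nu$ is translation invariant, so $[(hD-\theta)w]_\nu\le C_n\sigma\gamma[w]_\nu$.

Since $|G_r-I|\le\sigma\gamma$, we conclude that, if $\sigma=\sigma(n)$ is small,
$$\big[\nu\cdot G_r\,hDw-(\nu\cdot\theta)w\big]_\nu\le\tfrac\gamma2[w]_\nu .\tag{A.1}$$

The current $J=\operatorname{Re}(\overline w\,G_r\,hDw)$ is Lipschitz and belongs to $W^{1,1}(\mathbb R^n)$. Since $G_r$ is real and symmetric,
$$\operatorname{div}J=\operatorname{Re}\Big(\overline w\sum_{i,j}(\partial_ig_r^{ij})\,hD_jw\Big)-h^{-1}\operatorname{Im}(\overline w\,L_rw).$$
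Also $\|hDw\|\le2\|w\|$. The divergence theorem on a half-space gives, for every $s$,
$$\Big|\int_{x\cdot\nu=s}J\cdot\nu\Big|\le C\|w\|\big(\|w\|+h^{-1}\|L_rw\|\big).$$
By (A.1), the left-hand side is at least $\gamma\int_{x\cdot\nu=s}|w|^2-\frac\gamma2[w]_\nu^2$. Taking the supremum over $s$ proves the lemma. ∎

*Proof of Lemma 2.4.* We may assume that $E_h(u)=1$. Elliptic regularity gives $\|u\|+h\|\nabla u\|+h^2\|\nabla^2u\|\le C$. Because of the boundary condition, $\tilde u$ and its first derivatives have no jump across $\{x_n=0\}$. Thus $\tilde u\in H^2$ near $0$, with the same bounds.

In $B_r\cap M$, the operators $L_r$ and $-h^2\Delta-1$ differ by $h$ times a first-order operator in $hD$ with bounded coefficients. Moreover, $L_r$ commutes with $x\mapsto\bar x$. Hence $\|L_r\tilde u\|_{L^2(B_r)}\le Ch$. For $h\le r$, the Leibniz rule now gives $\|v_r\|_{2,h}\le C$ and
$$\|L_rv_r\|\le Ch+C\,\frac hr\sum_{|\alpha|\le1}\|(hD)^\alpha\tilde u\|_{L^2(B_r)}.\tag{A.2}$$
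It remains to bound the last sum by $Cr^{1/2}$.

Put $b=\sum b_i$. Fix a small $R\le1$ such that $\Lambda R\le\sigma$ and Lemma 2.2(ii) applies to $b$ with radius $R$. Set $r_0=R/4$. By (A.2) with radius $R$, we have $\|L_Rv_R\|\le Ch$. For $|\alpha|\le1$, Lemmas 2.2 and 2.3 then give
$$\big[(hD)^\alpha b_i(hD)v_R\big]_{\theta_i'}\le C,\qquad \|(hD)^\alpha(1-b(hD))v_R\|\le Ch .$$
The first function has norm at most $Cr^{1/2}$ on $B_r$, since $B_r$ lies in a slab of width $2r$. So does the second, since $h\le r\le r^{1/2}$. As $v_R=\tilde u$ on $B_r$, the proof is complete. ∎

*Proof of Lemma 2.5.* All the functions $\Delta^ju$ satisfy the boundary condition, and the spectral theorem gives $\|(-h^2\Delta)^ju-u\|\le C_jh$. Dilate $B(x,h)\cap M$ to unit size. The coefficients of the rescaled Laplacian are bounded together with all their derivatives, uniformly in $x$ and $h$. Iterating the local elliptic estimates, in the interior or at the boundary, and applying the Sobolev embedding, we obtain
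$$|u(x)|+h|\nabla u(x)|\le Ch^{-n/2}\sum_{j=0}^{n}\|(h^2\Delta)^ju\|_{L^2(B(x,h)\cap M)}\le Ch^{-n/2}\big(\|\tilde u\|_{L^2(B(x,h))}+h\big).$$
Multiplying by $h^{(n-1)/2}$ gives the claim. ∎

## Appendix B. Proof of Proposition 4.6

Let $\mu=(n-1)/2$, and let $f\in C_c^\infty(U)$ be even, with $\int f\neq0$. In polar coordinates $x=t\theta$, set
$$w(x)=\frac12\Big(\frac\lambda{2\pi}\Big)^{\mu}\int_Sf(\omega)e^{i\lambda\omega\cdot x}\,d\omega,\qquad w_0(x)=t^{-\mu}\cos\Big(\lambda t-\frac{\mu\pi}2\Big)f(\theta).$$
By stationary phase, $|w|\le Ct^{-\mu}$. Moreover, $w-w_0=O(\lambda^{-1})$ and $\nabla(w-w_0)=O(1)$ on compact subsets of $\mathbb R^n\setminus\{0\}$. We also have $(\Delta+\lambda^2)w=0$ and
$$(\Delta+\lambda^2)w_0=t^{-\mu-2}\cos\Big(\lambda t-\frac{\mu\pi}2\Big)\big(\Delta_Sf-\mu(\mu-1)f\big).$$

Choose $\lambda=\lambda_k\to\infty$ so that the radial factor of $w_0$ vanishes at $t=1$ in the Dirichlet case, or so that its derivative does in the Neumann case. The support of $w_0$ meets $\partial\Omega$ only in $U$, and near $U$ the domain coincides with $B_1$. Hence $w_0$ satisfies the boundary condition.

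Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $0$, and put $W=\zeta w+(1-\zeta)w_0$ and $h=1/\lambda$. Then $W$ belongs to the domain of $\Delta$, and for large $\lambda$
$$\|W\|\le C,\qquad\|(\Delta+\lambda^2)W\|\le C,\qquad\|W\|_{L^2(B_h)}=\kappa h^{1/2},$$
with $\kappa>0$ independent of $\lambda$.

Let $\Pi$ be the spectral projector of $P$ on $[\lambda-\lambda^{-1/2},\lambda+\lambda^{-1/2}]$. Frequencies $s\geq0$ outside this interval satisfy $|s^2-\lambda^2|\ge\lambda^{1/2}$, so $E_h(W-\Pi W)\le Ch^{1/2}$. Lemma 2.4 with $r=h$ gives $\|W-\Pi W\|_{L^2(B_h)}\le Ch$.

Therefore $\|\Pi W\|_{L^2(B_h)}\ge\frac\kappa2h^{1/2}$ for large $\lambda$, which implies $\|\Pi W\|_{L^\infty}\ge C^{-1}\lambda^{\mu}$. Since $\|\Pi W\|\le C$, the functions $\Pi W/\|\Pi W\|$ form the required cluster sequence. ∎
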